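\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\G}{{\mathbb G}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\p}{{\mathbb P}}
\newcommand{\bK}{{\mathbf K}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\ov}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\spe}{\operatorname{sp}}
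\newcommand{\Kpar}{K_0^{\rm par}}

\begin{document}

\title[The alternating sum of the de Rham bundles]{A formula for the alternating sum of the de Rham bundles in parabolic $K$-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Iyer and Simpson proved that the alternating sum of the parabolic de Rham bundles of a projective family has trivial Chern character in the rational Chow groups of positive degree. We determine the sum itself, in the integral Grothendieck group of parabolic bundles. After inverting a prime $\ell$ which does not divide the denominators of the weights, it is the class of a virtual local system with finite monodromy, the Brauer lift of the cohomology modulo $\ell$. The family need not be smooth, proper or semistable. In particular, a level structure at two primes makes the sum trivial in $K_0$. We also obtain bounds for the orders of its Chern classes.
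\end{abstract}

\maketitle

\begin{center}\textsc{Contents}\end{center}

1. Introduction

2. The Grothendieck group of parabolic bundles

3. The parabolic bundle associated to a local system

4. Families of curves

5. Main Theorem

6. Appendix: Steenbrink's theorem with a singular total space

7. References

\section{Introduction}

Let $S$ be a smooth connected complex projective variety, $D\subset S$ a simple normal crossing divisor, and $U=S-D$. A local system $V$ on $U$ with quasi-unipotent local monodromy extends canonically to a parabolic bundle $\ov V$ on $(S,D)$. If $n$ is a common denominator of the weights, then $\ov V$ is a vector bundle on the stack $S_n$ obtained by extracting an $n$-th root of each component of $D$. It is Deligne's extension with nilpotent residues on that stack \cite[\S\S 2--3]{IS}. For a smooth projective morphism $f:X\to U$, the local systems $R^if_*\C$ give the parabolic de Rham bundles $\ov\cH^i$. We study the element
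$$
\chi=\sum_i(-1)^i[\ov\cH^i]\ \in\ \Kpar(S,D):=\varinjlim_n K_0(S_n).
$$

Esnault conjectured that the Chern classes of each $\ov\cH^i$ are torsion in the Chow groups (see \cite[\S 1]{IS}). For semistable families, Maillot and R\"ossler \cite{MR} conjectured more precisely that $c_j(\ov\cH^i)$ is killed by $N_j$, where
$$
N_j=2\quad (j\mbox{ odd}),\qquad N_j=2\prod_{(p-1)\mid j}p^{1+v_p(j)}\quad(j\mbox{ even}).
$$
Esnault's conjecture holds in weight one, by work of Mumford \cite{Mu}, van der Geer \cite{vdG}, and Esnault and Viehweg \cite{EV2}.

The following is known about the alternating sum. For semistable families, Esnault and Viehweg \cite{EV2} showed that ${\rm ch}(\chi)$ lies in $CH^0(S)_\Q$, and Maillot and R\"ossler \cite[Th\'eor\`eme 1.2(d)]{MR} deduced $N_jc_j(\chi)=0$ from the Adams--Riemann--Roch theorem. Iyer and Simpson \cite[Theorems 1.1 and 5.1]{IS} proved the rational statement for all projective families. Recently Bishop and Zeng \cite[Theorem 1.3]{BZ} found all the universal relations among the Chern classes of $\chi|_U$ for smooth projective $f$. These are the relations which hold for finite \'etale coverings, a case studied by Fulton and MacPherson \cite{FM}.

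These results give relations satisfied by $\chi$. We give a formula for it. Fix a prime $\ell$ and an isomorphism $\C\cong\ov\Q_\ell$. For an $\ell$-adic unit $\lambda$, let $\langle\lambda\rangle$ be the root of unity of order prime to $\ell$ with the same residue. Suppose that the monodromy of $V$ preserves a $\ov\Z_\ell$-lattice, and let $\lambda_1(g),\dots,\lambda_r(g)$ be the eigenvalues of $g\in\pi_1(U)$. By a theorem of Green \cite[Theorem 1]{Gr}, the function
$$
g\longmapsto\langle\lambda_1(g)\rangle+\dots+\langle\lambda_r(g)\rangle
$$
is a virtual character of a finite quotient of $\pi_1(U)$. The corresponding virtual local system $\beta_\ell V$ is the \emph{Brauer lift} of the reduction of $V$.

\begin{theorem}\label{main}
Let $f:X\to U$ be any morphism of complex varieties, and let $L$ be a local system on $X$ with finite monodromy. Assume that the sheaves $V^i=R^if_!L$ are local systems. Put $\chi=\sum(-1)^i[\ov{V^i}]$, and let $n$ be a common denominator of the weights of the $\ov{V^i}$. Then for every prime $\ell\nmid n$,
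$$
\chi=\sum_i(-1)^i\,[\ov{\beta_\ell V^i}]\qquad\mbox{in }\ \Kpar(S,D)[1/\ell].
$$
If $\ell\mid n$, the two sides agree after applying a power of the Adams operation $\psi^\ell$.
\end{theorem}

The assumption on the $V^i$ always holds after shrinking $U$. The formulas for two different primes determine $\chi$ in $\Kpar(S,D)$, torsion included. As far as we know, the formula is new even for smooth families of curves with $D$ empty.

A local system with finite monodromy becomes trivial on a finite covering, so Theorem \ref{main} implies ${\rm ch}(\chi)\in CH^0(S)_\Q$. This contains the theorem of Iyer and Simpson, and gives the extension to non-projective families asked for in \cite[\S 5.2]{IS}. We also obtain the following integral statements.

\begin{corollary}\label{level}
Let $N$ be an integer divisible by two different primes. Suppose that each $V^i$ has a $\Z$-lattice which is stable under the monodromy, and on which the monodromy is trivial modulo $N$. Then the $\ov{V^i}$ are vector bundles on $S$, and
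$$
\sum_i(-1)^i[\ov{V^i}]=\Big(\sum_i(-1)^i\operatorname{rk}V^i\Big)[\cO_S]\qquad\mbox{in }K_0(S).
$$
\end{corollary}

For example, for a family of curves with level $6$ structure, Mumford's relation $c(\mathbb E)c(\mathbb E^\vee)=1$ for the extended Hodge bundle holds in the integral Chow ring of $S$. Corollary \ref{level} is an algebraic counterpart, for the alternating sum, of the theorem of Deligne and Sullivan \cite{DS} on the topological triviality of flat bundles.

\begin{corollary}\label{torsion}
Suppose that the monodromy of $L$ has rational traces, for instance $L=\C$. Then $\psi^\ell\chi=\chi$ in $K_0(S_n)[1/\ell]$ for every prime $\ell\nmid n$, and
$$
N_j\,c_j(\chi)=0\qquad\mbox{in }CH^j(S_n)\mbox{ for all }j\geq1 .
$$
For each $j$, no smaller positive integer works for all such $(f,L)$.
\end{corollary}

Here $CH^j(S_n)$ is the integral Chow group of \cite{EG}. If the local monodromy is unipotent, we can take $S_n=S$. For $L=\C$ and $f$ smooth and projective, the bound in even degree can be halved after restriction to $U$ \cite{BZ}.

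\begin{corollary}\label{single}
If all the $V^i$ but one have finite monodromy, then the identities in the three statements above hold for each $\ov{V^i}$ separately. This applies to smooth projective families of curves, of surfaces with $b_1=0$, and of complete intersections, with arbitrary degeneration along $D$.
\end{corollary}

We do not prove the conjectures of Esnault and of Maillot--R\"ossler for the individual weights of a general family.

As in \cite{BE} and \cite{IS}, we reduce the theorem to curves by fibring over a line (\S 5). We do not know a Riemann--Roch theorem which computes Brauer lifts, so for curves we use a different argument (\S 4). We write a curve by triangular equations and let the coefficients vary in a projective space. The difference of the two sides of the formula lives on a root stack over a blow-up of this space. The new curves which appear along the boundary have simpler equations. By induction the difference therefore descends to the projective space, where it is detected by rational cohomology. The use of Brauer lifts to control Adams operations goes back to Quillen \cite{Qu}.

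\section{The Grothendieck group of parabolic bundles}

From now on $\ell$ is fixed. We write $K(\cY)=K_0(\cY)[1/\ell]$ and $\Psi=\psi^\ell$. A \emph{function field} is a finitely generated extension of $\C$, and a \emph{pair} is $(S,D)$ as in the introduction. We identify parabolic bundles with vector bundles on root stacks (\cite{Bo}, \cite[Lemma 2.3]{IS}).

\subsection{Models of a function field}

A \emph{model} of a function field $F$ is a connected smooth proper Deligne--Mumford stack with projective coarse space, trivial generic stabilizer and function field $F$. The main examples are the root stacks $S_n$, and the quotients $[Y/G]$ of smooth projective varieties by generically free actions of finite groups. On a model, every coherent sheaf has a finite locally free resolution \cite{To}. Any two models are dominated by a third: resolve the closure of the generic diagonal in their product.

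\begin{lemma}\label{inj}
If $p:\cY'\to\cY$ is a morphism of models of $F$, then $p^*$ is injective on $K_0$.
\end{lemma}
\begin{proof}
\'Etale locally on $\cY$, the map $p$ is the map to a coarse space, followed by a proper birational map to a smooth variety. The coarse space has quotient singularities, which are rational. Hence $Rp_*\cO=\cO$ and $p_*p^*=1$.
\end{proof}

Put $\bK(F)=\varinjlim K(\cY)$, the limit being over all models. This ring contains every $K(\cY)$, and hence $\Kpar(S,D)[1/\ell]$ for every pair with function field $F$. An extension $F\subset F'$ gives a map $\bK(F)\to\bK(F')$. It is injective if the extension is purely transcendental, since $\cY\times\p^r$ is then a model of $F'$.

\subsection{Adams operations}

\begin{definition}
An element of $K(\cY)$ or of $\bK(F)$ is \emph{negligible} if it is killed by a power of $\Psi$.
\end{definition}

The negligible elements form an ideal. For a finite group $G$, let $\varepsilon_G$ be the characteristic function of the set of elements of order prime to $\ell$. By Brauer's characterization of characters, $\varepsilon_G$ belongs to $K(BG)$, the representation ring with $\ell$ inverted.

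\begin{lemma}\label{adams}
{\rm (a)} If $\ell\nmid n$, then $\Psi$ is injective on $K(S_n)$.

{\rm (b)} Let $Y$ be a smooth quasi-projective $G$-variety. An element $y\in K([Y/G])$ is negligible if and only if $\varepsilon_Gy=0$. Thus any $K(BG)$-linear map between two such groups preserves negligible elements.
\end{lemma}
\begin{proof}
In case (a) put $\varepsilon=1$ and $m=n$. In case (b) put $\varepsilon=\varepsilon_G$, and let $m$ be the prime-to-$\ell$ part of $|G|$. We have $\varepsilon\Psi(\varepsilon)=\varepsilon$, and $\Psi^N\varepsilon=1$ for large $N$. So $\varepsilon y=0$ implies that $y$ is negligible. It remains to prove the converse in both cases. By the splitting principle we may pass to a flag bundle $\cY$, on which $y$ is a linear combination of line bundles $\cL_i$.

We claim that $u=\varepsilon(\cL_i^m-1)$ is nilpotent. Its character vanishes on every geometric stabilizer. The $K_0$ of a residual gerbe injects into the representation ring of its geometric stabilizer, by semisimplicity. So $u$ vanishes on every residual gerbe. By the localization sequence, multiplication by $u$ lowers the filtration of $K(\cY)$ by dimension of support. This proves the claim.

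Let $B$ be the $\Z[1/\ell]$-subalgebra of $\varepsilon K(\cY)$ generated by the $\varepsilon\cL_i$. The formula $\phi(b)=\varepsilon\Psi(b)$ defines a ring endomorphism of $B$ with $\phi(\varepsilon\cL_i)=\varepsilon\cL_i^\ell$. In $\Z[1/\ell][t]/(t^m-1)^M$, the element $t$ is a polynomial in $t^\ell$. Indeed this is true modulo the nilpotent ideal $(t^m-1)$, and that ideal is also generated by $t^{\ell m}-1$. Hence $\phi$ is surjective. As $B$ is noetherian, $\phi$ is injective. Finally $\phi^N(\varepsilon y)=\varepsilon\Psi^Ny$, so $\Psi^Ny=0$ implies $\varepsilon y=0$.
\end{proof}

\subsection{Descent}

Let $p:\cY'\to\cY$ be one of the following:
\begin{itemize}
\item the blow-up of a smooth projective variety along a smooth connected centre $B$ of codimension $c$;
\item the $c$-th root construction along a smooth connected divisor $B$ of a model $\cY$, where $B$ has trivial generic stabilizer.
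\end{itemize}
Let $\iota:E\to\cY'$ be the reduced preimage of $B$, and put $\cL=\cO_E(E)$. Then $E$ is a projective bundle or a root gerbe over $B$. In both cases one has (\cite{Or}, \cite[\S 4]{BLS})
\begin{equation}\label{sod}
K(E)=\bigoplus_{a=0}^{c-1}K(B)\cL^a,\qquad K(\cY')=p^*K(\cY)+\sum_{a=1}^{c-1}\iota_*\big(K(B)\cL^a\big).
\end{equation}

\begin{lemma}\label{descent}
Let $y\in K(\cY')$. Suppose that there is a morphism of models $B'\to B$ such that the pullback of $\iota^*y$ to $E\times_BB'$ comes from $K(B')$. Then $y\in p^*K(\cY)$.
\end{lemma}
\begin{proof}
The first decomposition in \eqref{sod} is compatible with base change. So Lemma \ref{inj} gives $\iota^*y\in K(B)$. Write $y=p^*y_0+\sum_{a=1}^{c-1}\iota_*(b_a\cL^a)$. Then
$$
\iota^*y=y_0|_B+\sum_{a=1}^{c-1}b_a(\cL^a-\cL^{a-1}).
$$
The coefficients of $\cL^{c-1},\dots,\cL$ show successively that $b_{c-1},\dots,b_1$ vanish.
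\end{proof}

\section{The parabolic bundle associated to a local system}

\subsection{Good classes}

Let $X$ be a smooth connected quasi-projective variety. Call a complex local system on $X$ \emph{admissible} if it is quasi-unipotent at infinity and its monodromy preserves a $\ov\Z_\ell$-lattice. Since $\pi_1(X)$ is finitely generated, the lattice is then defined over a finite extension of $\Z_\ell$. Let $R(X)$ be the Grothendieck ring of admissible local systems. For a function field $F$, let $R(F)$ be the limit of the $R(X)$ over the varieties $X$ with function field $F$.

Deligne's extension with nilpotent residues \cite{De1} is exact, and it commutes with tensor operations and pullbacks. So we have a ring homomorphism $V\mapsto\ov V$ from $R(S-D)$ to $\Kpar(S,D)$, compatible with morphisms of pairs, and in the limit a homomorphism $R(F)\to\bK(F)$. Suppose that $[Y/G]$ is a model of $F$, and that the pullback of $V$ to $Y$ is a local system outside an invariant normal crossing divisor, with unipotent local monodromy. Then $\ov V$ is also the class of the equivariant Deligne extension on $Y$. Such models exist: adjoin roots of local equations of the boundary, take a Galois closure, and resolve equivariantly.

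The Brauer lift $\beta=\beta_\ell$ is an idempotent ring endomorphism of $R(X)$ which commutes with pullbacks. One has $\beta V=\beta V'$ if and only if $V$ and $V'$ have the same reduction in the Grothendieck group of $\ov{\mathbb F}_\ell$-local systems.

Let $f:X\to T$ be a morphism to an irreducible variety. If $V$ is admissible, the $R^if_!V$ are admissible on a dense open subset of $T$. The lattices come from constructibility, and quasi-unipotence is the monodromy theorem with coefficients \cite{Ka}. We put $f_!V=\sum(-1)^i[R^if_!V]\in R(\C(T))$. This is compatible with composition and additive for stratifications of $X$. Since $Rf_!$ commutes with derived reduction of the coefficients,
\begin{equation}\label{red}
\beta V=\beta V'\quad\Longrightarrow\quad\beta f_!V=\beta f_!V'.
\end{equation}

\begin{definition}
Put $\delta(V)=\ov V-\ov{\beta V}$. A class $V$ is \emph{good} if $\delta(V)$ is negligible. We write $V\sim V'$ if $V-V'$ is good.
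\end{definition}

\begin{lemma}\label{formal}
{\rm (a)} The good classes form a subring, stable under pullback by any morphism of smooth varieties. Goodness can be tested on a dense open subset, or after a purely transcendental extension of the function field.

{\rm (b)} Local systems with finite monodromy are good.

{\rm (c)} The direct image of a good class under a finite \'etale map is good.

{\rm (d)} Let $\Theta\to T'$ be an isogeny of tori with kernel $\mu$, and let $\cK_\alpha$ be the local system on $T'$ attached to a character $\alpha$ of $\mu$. Let $\mu'$ be the prime-to-$\ell$ part of $\mu$. For classes $V_\alpha\in R(F)$, the sum $\sum_\alpha V_\alpha\boxtimes\cK_\alpha$ is good if and only if
$$
V^\xi:=\sum_{\alpha|_{\mu'}=\xi}V_\alpha
$$
is good for every character $\xi$ of $\mu'$.
\end{lemma}
\begin{proof}
(a) This follows from the compatibilities above and the injectivity statements of \S 2.1.

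(b) If $\rho$ is a representation of a finite group, the character $\rho-\beta\rho$ vanishes on the elements of order prime to $\ell$. So it is killed by a power of $\Psi$.

(c) Let $g$ correspond to $F\subset F'$. Choose a model $[Y/G]$ of $F$, with $F'=\C(Y)^{G'}$ for a subgroup $G'$, on which the constituents of $V$ and $\beta V$ have unipotent local monodromy. Then $\ov{g_*(V-\beta V)}$ is the direct image of $\delta(V)$ under the $G$-map $G\times^{G'}Y\to Y$. It is negligible by Lemma \ref{adams}(b). By \eqref{red} it equals $\delta(g_*V)-\delta(g_*\beta V)$, and $g_*\beta V$ is good by (b).

(d) Regard $\xi=\alpha|_{\mu'}$ as a character of $\mu$ which is trivial on the $\ell$-part, so that $\beta\cK_\alpha=\cK_\xi$. By (b), the image of our sum under $\delta$ is $\sum_\xi\delta(V^\xi)\,\ov\cK_\xi$ modulo negligible elements. This gives one implication. For the other, compactify $\Theta$ to a product $\ov\Theta$ of projective lines. The last element lives on a model $\cY\times[\ov\Theta/\mu]$. Restrict it to $\cY\times B\mu$ at a fixed point. The group $K(\cY\times B\mu)$ is free over $K(\cY)$ on the characters of $\mu$, and $\Psi$ permutes the $\xi$. So if the sum is negligible, each $\delta(V^\xi)$ is.
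\end{proof}

\subsection{Specialization}

Let $v$ be a divisorial valuation of $F$ with residue field $\kappa$, and let $V$ be an admissible local system. Choose a pair $(S,D)$ such that $V$ is defined on $S-D$ and $v$ corresponds to a component $D_1$ of $D$. Let $F_v$ be the function field of the normal bundle of $D_1$. Thus $F_v=\kappa(t)$, where $t$ is the initial form of a uniformizer.

The restriction of $V$ to a punctured tubular neighbourhood of the open stratum of $D_1$ is a local system $\spe_vV$ on the punctured normal bundle. This is Verdier's specialization \cite{Ve}; see also \cite[\S 15]{De2}. It is a restriction along a homomorphism of fundamental groups, so it commutes with $\beta$.

Choose $n$ so that $\ov V$ is a bundle on $S_n$, and let $\cE\subset S_n$ be the reduced preimage of $D_1$. The $\p^1$-bundle $\cN=\p(\cO_\cE(\cE)\oplus\cO)$ over $\cE$ is a root stack of the completed normal bundle of $D_1$. It is a model of $F_v$.

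\begin{lemma}\label{spec}
The local system $\spe_vV$ is admissible, and $\ov{\spe_vV}$ is the pullback of $\ov V|_\cE$ to $\cN$. Consequently, for $n$ divisible enough, $\delta(\spe_vV)$ is the pullback of $\delta(V)|_\cE$, and $\spe_v:R(F)\to R(F_v)$ preserves good classes.
\end{lemma}
\begin{proof}
Give $\cN$ the boundary formed by its two sections and the preimages of the other components of $D$. Taking initial forms identifies the pullback of $\Omega^1_{S_n}(\log)|_\cE$ with $\Omega^1_\cN(\log)$. So the connection of $\ov V$ induces a logarithmic connection on the pullback of $\ov V|_\cE$.

In suitable local analytic frames the connection of $\ov V$ is $d+\sum A_i\,d\log z_i$, with constant commuting nilpotent matrices $A_i$. The induced connection has the same expression, with $z_1$ now the coordinate on the fibre of the normal bundle. It is the limit of the given connection under the deformation to the normal bundle, so its local system is $\spe_vV$. Its residues are the $A_i$, together with $-A_1$ at infinity, and they are nilpotent.
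\end{proof}

\subsection{A criterion over projective space}

\begin{proposition}\label{criterion}
Let $F=\C(\p^r)$ and $V\in R(F)$. Suppose that for every divisorial valuation $v$ of $F$, with centre $z\in\p^r$, there is a class $V_v\in R(\kappa(z))$ such that $\spe_vV\sim V_v$ in $R(F_v)$. Then $V$ is good.
\end{proposition}
\begin{proof}
By Hironaka's theorem there is a pair $(S,D)$, obtained from $\p^r$ by blowing up smooth connected centres, such that $V$ is defined on $S-D$ and $D$ contains all the exceptional divisors. Choose $n$ so that the constituents of $V$ and $\beta V$ extend to bundles on $S_n$. Choose $N$ such that
\begin{equation}\label{same}
\Psi^N\delta(\spe_vV)=\Psi^N\delta(V_v)
\end{equation}
for the valuations $v$ of all the components of $D$.

The map $S_n\to\p^r$ is a composite of steps $p:\cY'\to\cY$ as in \S 2.3. We show that $\Psi^N\delta(V)$ descends through each of them in turn. Suppose that it comes from $y\in K(\cY')$. Let $E$, $B$, $\cL$ be as in \S 2.3, and let $v$ be the valuation of the corresponding component of $D$.

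The $\p^1$-bundle $\cN'=\p(\cL\oplus\cO)$ over $E$ is a model of $F_v$. By Lemma \ref{spec}, the left side of \eqref{same} is represented by the pullback of $\iota^*y$ to $\cN'$. Since $\kappa(z)\subset\C(B)$, the right side comes from an element $b\in K(B')$, for some model $B'\to B$. By Lemma \ref{inj}, the pullbacks of $\iota^*y$ and $b$ agree on $\cN'\times_BB'$. Hence they agree on $E\times_BB'$, and $y$ descends to $\cY$ by Lemma \ref{descent}.

Thus $\Psi^N\delta(V)$ comes from an element $y\in K(\p^r)$ of rank zero. On a smooth projective variety, a logarithmic connection with nilpotent residues has vanishing Chern classes in rational cohomology \cite[Appendix B]{EV1}. Pulling back to such a variety dominating $S_n$, we get ${\rm ch}(y)=0$ in $H^*(\p^r,\Q)$. The Chern character is injective on $K(\p^r)$, so $y=0$.
\end{proof}

\section{Families of curves}

For a separated scheme $C$ of finite type over a function field $F$, let $h(C)\in R(F)$ be the class $f_!\C$, where $f$ is any spreading out of $C$.

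\begin{theorem}\label{curves}
For every curve $C$ over every function field, $h(C)$ is good.
\end{theorem}

Modulo classes with finite monodromy, $h(C)$ depends only on the function fields of the components of $C_{\rm red}$, and components of geometric genus zero contribute nothing. By Lemma \ref{formal}(c), each component may be regarded as a curve over its own field of constants. We use these remarks without further comment.

\subsection{Triangular systems}

Let $s\geq1$ and $d_1,\dots,d_s\geq2$. A \emph{system} of type $(d_1,\dots,d_s)$ over a field $F$ is a sequence $P=(P_1,\dots,P_s)$ of polynomials
$$
P_j=y_j^{d_j}+\sum_{i=2}^{d_j}a_{j,i}\,y_j^{d_j-i},\qquad a_{j,i}\in F[x,y_1,\dots,y_{j-1}],
$$
where $P_j\neq y_j^{d_j}$ and each $a_{j,i}$ has degree $<d_k$ in $y_k$ for all $k<j$. Note that there is no term with $i=1$. These equations define a curve $C_P\subset\A^{s+1}$, finite and flat of degree $d=d_1\cdots d_s$ over the $x$-line. We call $P$ \emph{irreducible} if $C_P$ is geometrically integral. The \emph{support} $A(P)$ is the set of pairs consisting of an index $j$ and a monomial which occurs in $P_j-y_j^{d_j}$.

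Any tower of finite extensions $F(x)=M_0\subsetneq\dots\subsetneq M_s$, with $M_s$ regular over $F$, is given by an irreducible system. Indeed, choose a primitive element of trace zero at each step, and multiply it by a polynomial in $x$ to clear the denominators.

Put
$$
m(P)=\max_i\frac{\deg a_{1,i}}{i},\qquad I(P)=\{i:\ \deg a_{1,i}=i\,m(P)\}.
$$
If $P$ is irreducible then $m(P)>0$. Call $P$ \emph{centred} if, for some $i\in I(P)$, the coefficient of $x^{i\,m(P)-1}$ in $a_{1,i}$ is zero. This can always be arranged by a translation of $x$, which changes neither the type nor $m(P)$ nor $I(P)$. Define
$$
\gamma(P)=\big(d,\ -s,\ m(P),\ |I(P)|\big).
$$
These vectors are well ordered lexicographically, since $2^s\leq d$ and $d!\,m(P)$ is a nonnegative integer.

It suffices to prove that $h(C_P)$ is good for centred irreducible systems $P$. We do so by induction on $(\gamma(P),|A(P)|)$, for all function fields at once. Fix such a system $P^0$, with support $A$ and invariants $d,s,m,I,\gamma$. The induction hypothesis shows that the following classes are good:
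\begin{enumerate}
\item[(H1)] $h(C)$, if $C$ maps to the line and every geometric component of $C_{\rm red}$ has positive degree $<d$. This includes $C=C_Q$ for a system $Q$ of the same type as $P^0$ which is not irreducible.
\item[(H2)] $h(C_Q)$, if $Q$ is irreducible and $\gamma(Q)<\gamma$.
\item[(H3)] $h(C_Q)$, if $Q$ is irreducible, of the same type as $P^0$, and $A(Q)\subsetneq A$.
\end{enumerate}
For (H3), note that either $\gamma(Q)<\gamma$, or else $m(Q)=m$ and $I(Q)=I$. In the latter case $Q$ is centred.

The systems with the type of $P^0$ and with support exactly $A$ form the torus $T_A=\G_m^A$. They are all centred. An element $\theta=(b,c_1,\dots,c_s)$ of $\Theta=\G_m^{s+1}$ acts on them by
$$
(\theta P)_j=c_j^{-d_j}P_j(bx,c_1y_1,\dots,c_jy_j).
$$
This action is given by a homomorphism $\Theta\to T_A$, whose kernel $\mu$ acts on each $C_P$. If $\mu$ is infinite, then $\G_m$ acts nontrivially on $C_{P^0}$. This curve then has genus zero and we are done. So we assume that $\mu$ is finite.

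\subsection{Degenerations of a system}

\begin{lemma}\label{degen}
Let $F$ be a function field, $P\in T_A(F)$, and $v$ a divisorial valuation of $F$. Let $v(P)\in\Z^A$ be the vector of valuations of the coefficients.

{\rm (a)} If $v(P)=0$ and $\wt P$ is the reduction of $P$, then $\spe_vh(C_P)\sim h(C_{\wt P})$.

{\rm (b)} If $v(P)$ is not the image of a rational cocharacter of $\Theta$, then $\spe_vh(C_P)$ is good.
\end{lemma}
\begin{proof}
The coordinate ring of $C_P$ has a basis formed by the monomials of degree $<d_j$ in each $y_j$. We call these the reduced monomials. Suppose that $v(P)=0$ and that $\wt P$ is irreducible. Then, over any valued extension of $F$, the maximum of the absolute values of the coefficients in this basis is multiplicative. We call it the \emph{monomial norm}. In particular $P$ is then irreducible. So if $P$ is not irreducible, all the classes in the statement are good by (H1) and Lemma \ref{spec}. We assume from now on that $P$ is irreducible.

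\smallskip
\emph{Step 1: semistable reduction.}
Let $\pi$ be a uniformizer, give $F(t)$ the Gauss valuation, and put $F_e=F(t)(\sigma)$ with $\sigma^e=\pi/t$. This field has uniformizer $\sigma$ and residue field $\kappa(t)=F_v$. The equation $\pi=t\sigma^e$ describes the deformation to the normal bundle, after a ramified change of parameter. So $\spe_v$ is pullback to $F_e$ followed by nearby cycles along $\sigma=0$.

Take $e$ divisible enough. By the stable reduction theorem and Abhyankar's lemma, the smooth projective model of $C_P$ has a semistable model over the valuation ring of $F_e$. The nearby $H^1$ has a filtration whose quotients are the $H^1$ of the normalized special fibre, and the $H^1$ and $H_1$ of the dual graph. The last two have finite monodromy. Hence
\begin{equation}\label{sum}
\spe_vh(C_P)\sim\sum_\Gamma h(\Gamma),
\end{equation}
where $\Gamma$ runs over the components of positive geometric genus of the special fibre.

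\smallskip
\emph{Step 2: equations for a component.}
Fix $\Gamma$, with field of constants $k\supset F_v$. Let $F^\sharp$ be obtained from the henselization of $F_e$ by making the unramified extension with residue field $k$ and adjoining a compatible system of roots of $\sigma$. Its value group is divisible. The component $\Gamma$ defines an absolute value on $F^\sharp(C_P)$, with the same value group and with residue field $k(\Gamma)$. Since $\Gamma$ is geometrically irreducible over $k$, this absolute value has a Galois invariant extension to the function field over the algebraic closure of $F^\sharp$.

On rational functions of $x$ this extension is residually transcendental, so it is the Gauss norm of a closed disc. The disc is Galois stable and the residue characteristic is zero. So the disc contains a point $a\in F^\sharp$, namely the average of the conjugates of any of its points. We take $a=0$ if the disc contains $0$. Choose $b,c_j\in F^\sharp$ such that $|b|$ is the radius and $|c_j|=|y_j|$. Let $Q$ be the system obtained by rewriting $P$ in the variables
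$$
x'=(x-a)/b,\qquad y_j'=y_j/c_j .
$$

Put $M_j=F^\sharp(x,y_1,\dots,y_j)$, and denote residues by a tilde. Then
$$
k(x')=\wt M_0\subset\dots\subset\wt M_s=k(\Gamma),\qquad[\wt M_j:\wt M_{j-1}]\leq d_j.
$$
If one of these inequalities is strict, $h(\Gamma)$ is good by (H1).

Suppose that they are all equalities. Then the valuation ring of $M_j$ is free over that of $M_{j-1}$, on a lift of a residue basis. So the characteristic polynomial $Q_j$ of $y'_j$ over $M_{j-1}$ is integral, and it reduces to the characteristic polynomial of $\wt y'_j$. Thus $\wt y_j'$ is nonzero and has trace zero, so it does not lie in $\wt M_{j-1}$. If some $\wt y_j'$ fails to generate $\wt M_j$ over $\wt M_{j-1}$, the tower can be refined to one of length $s+1$. Then $h(\Gamma)$ is good by (H2).

In the remaining case, the residues of the reduced monomials in $x',y'_1,\dots,y'_s$ are linearly independent over $k$. So the absolute value of a linear combination of these monomials is the maximum of the absolute values of its coefficients. It follows that all the coefficients of $Q$ are integral. Its reduction $\wt Q$ is an irreducible system of the same type as $P$, with function field $k(\Gamma)$.

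\smallskip
\emph{Step 3: the position of the disc.}
Suppose that the disc does not contain $0$, so that $|a|>|b|$. Let $i\in I$ be an index for which $P$ is centred. In $Q_1$, the coefficient of $(x')^{im-1}(y_1')^{d_1-i}$ is $im\,a/b$ times the coefficient of $(x')^{im}(y_1')^{d_1-i}$. The former is integral, so the latter reduces to zero. Also, no $a_{1,i'}$ increases in degree from $P$ to $\wt Q$. Hence $\gamma(\wt Q)<\gamma$, and $h(\Gamma)$ is good by (H2).

Suppose that $a=0$. Then $Q=\theta P$ with $\theta=(b,c_1,\dots,c_s)$, and $A(\wt Q)\subset A$. By (H3), $h(\Gamma)$ is good unless all the coefficients of $\theta P$ are units. In case (b) this cannot happen, so (b) follows from \eqref{sum}.

In case (a) it forces the coordinates of $\theta$ to be units, because $\mu$ is finite. We may then take $\theta=1$. So $\wt P$ is irreducible of positive genus, and $\Gamma$ is the component defined by the monomial norm. Conversely, suppose that $\wt P$ is irreducible of positive genus. Then the monomial norm defines exactly one component of the special fibre, since a valuation whose residue curve has positive genus appears on every semistable model. This component is birational to $C_{\wt P}$ over $F_v$. In all other cases $h(C_{\wt P})$ is good, and so is every term of \eqref{sum}. This proves (a).
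\end{proof}

\subsection{Proof of Theorem \ref{curves}}

Let $T'$ be the image of $\Theta$ in $T_A$, and choose a subtorus $T$ with $T_A=T\times T'$. For a scheme-theoretic point $z\in T$, let $h_\alpha(z)\in R(\kappa(z))$ be the isotypic parts of $h(C_z)$ under $\mu$. The family of curves over $\{z\}\times T'$ is the twist of $C_z$ by the $\mu$-torsor $\Theta\to T'$. With the appropriate indexing of the characters, its class is
$$
\sum_\alpha h_\alpha(z)\boxtimes\cK_\alpha .
$$
Define $h^\xi(z)$ as in Lemma \ref{formal}(d). Let $\eta$ be the generic point of $T$, and let $P$ be the generic point of $T_A$.

Embed $T$ as the standard torus of a projective space $\p^r$. Let $v$ be a divisorial valuation of $\C(T)$ with centre $z\in\p^r$. The product of its divisor with $T'$ defines a valuation $v'$ of $\C(T_A)$, and
$$
\spe_{v'}h(C_P)=\sum_\alpha\spe_vh_\alpha(\eta)\boxtimes\cK_\alpha .
$$
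If $z\in T$, then $v'(P)=0$. Lemmas \ref{degen}(a) and \ref{formal}(d) give $\spe_vh^\xi(\eta)\sim h^\xi(z)$ for every $\xi$. If $z\notin T$, then $v'(P)$ is a nonzero cocharacter of $T$. Lemmas \ref{degen}(b) and \ref{formal}(d) give $\spe_vh^\xi(\eta)\sim0$. By Proposition \ref{criterion}, every $h^\xi(\eta)$ is good. Hence $h(C_P)$ is good.

Now let $z$ be any non-generic point of $T_A$. Blowing up its closure gives a divisorial valuation $v$ with centre $z$, such that $\C(T_A)_v$ is purely transcendental over $\kappa(z)$. By Lemmas \ref{spec} and \ref{degen}(a), $h(C_z)$ is good over this extension. So it is good over $\kappa(z)$. The system $P^0$ is a base change of a point of $T_A$, so $h(C_{P^0})$ is good. This completes the induction. \qed

\begin{corollary}\label{rankone}
Let $f:X\to U$ be a smooth morphism of relative dimension one, and let $L$ be a rank one local system on $X$ of finite order $m$ prime to $\ell$. Then $f_!L$ is good.
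\end{corollary}
\begin{proof}
Put $F=\C(U)$, and let $C$ be the generic fibre of the $\mu_m$-torsor over $X$ defined by $L$. Then $f_!L$ is an isotypic part of $h(C)$. Apply Theorem \ref{curves} to the twist of $C$ over $F(u)$ by the torsor of $m$-th roots of $u$. Conclude by Lemma \ref{formal}(d), with $\mu=\mu'=\mu_m$.
\end{proof}

\section{Main Theorem}

\subsection{The main statement}

We prove a more general statement, in which the coefficients may have infinite monodromy.

\begin{theorem}\label{general}
Let $f:X\to U$ be a morphism of smooth connected quasi-projective varieties. If $V\in R(X)$ is good, then $f_!V\in R(\C(U))$ is good.
\end{theorem}

\subsection{Families of punctured lines}

A \emph{punctured line} over $U$ is the projection $q:X\to U$, where $X=\{g\neq0\}\subset\A^1\times U$ and $g\in\cO(U)[x]$ is monic of degree $r\geq2$ with invertible discriminant. For a local system $V$ on $X$, the $R^iq_!V$ are local systems on $U$.

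The next proof localizes the direct image at the zeros of a logarithmic form with nonzero residues. This device is familiar from formulas for the determinant of cohomology; compare \cite{BE}.

\begin{proposition}\label{line}
Let $q:X\to U$ be a punctured line and $V\in R(X)$. If $\ov V$ is negligible, then so is $\ov{q_!V}$.
\end{proposition}
\begin{proof}
Write $V=V_1-V_2$ with $V_1,V_2$ admissible. Let $H$ be the finite monodromy group of a lattice of $V_1\oplus V_2$ modulo $\ell^2$, and let $X'\to X$ be the corresponding $H$-torsor. A root of unity congruent to $1$ modulo $\ell^2$ equals $1$. So on $X'$ all the local monodromies of $V_1$ and $V_2$ are unipotent.

\smallskip
\emph{Step 1: compactification.}
Take a connected finite \'etale covering of $U$ over which $g$ splits. Compactify an open subset of it to a pair $(Y_1,J_1)$, so that the map defined by the roots of $g$ and by $\infty$ extends to $Y_1\to\ov M_{0,r+1}$. Next choose a pair $(Y,J)$ with an action of a finite group $G$, such that $[Y/G]$ is a model of $\C(U)$. We can arrange that $(Y,J)$ maps to $(Y_1,J_1)$, and that the pullback of each component of $J_1$ is divisible by $|H|$.

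Let $q:\cP\to Y$ be the resulting stable pointed curve of genus zero. The group $G$ acts on it, permuting the $r$ finite markings. Let $\cP^*\subset\cP$ be the complement of the nodes and the markings. It is a smooth $G$-variety. Let $\nu:C\to\cP$ be the normalization of $\cP$ in $X'\times_U(Y-J)$. It carries an action of $G\times H$.

We describe $\nu$ locally. Near a point of $\cP^*$, the local fundamental group of the complement of the boundary maps to the $|H|$-th powers in the corresponding abelian group over $Y_1$. So it acts trivially on the torsor, and $\nu$ is an $H$-torsor over $\cP^*$. Near a marking $z=0$ it follows that each branch of $\nu$ has the form $z=w^e$.

Near a node, $\cP$ has an equation $z_1z_2=\prod t_i^{a_i}$, where the $t_i$ define $J$. The local fundamental group of the complement of the boundary is
$$
\Big\{(b_1,b_2,(k_i)):\ b_1+b_2=\sum a_ik_i\Big\}.
$$
The loops around the components of $q^{-1}(J)$ are $(a_i,0,\mathbf e_i)$ and $(0,a_i,\mathbf e_i)$, where the $\mathbf e_i$ are the standard basis vectors. They act trivially, and the quotient by them is cyclic of order $\gcd(a_i)$. So each branch of $\nu$ has the form
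$$
z_1=w_1^e,\qquad z_2=w_2^e,\qquad w_1w_2=\prod t_i^{a_i/e}.
$$

Thus $q_C:C\to Y$ is a family of nodal curves with smooth components. The reduced preimage $\Sigma$ of the markings is \'etale over $Y$. If $\omega$ is the relative dualizing sheaf of $\cP$ twisted by the markings, then $\nu^*\omega=\omega_{C/Y}(\Sigma)$.

\smallskip
\emph{Step 2: a formula for the direct image.}
Let $W$ be $V_1$ or $V_2$, and let $\cV$ be its extension to $C$ given by Proposition \ref{steenbrink}. By that proposition, $\ov{q_!W}$ is the $H$-invariant part of
$$
q_{C*}\big([\cV(-\Sigma)]-[\cV(-\Sigma)\otimes\nu^*\omega]\big).
$$

The relative form $dg/g$ extends to a $G$-invariant section of $\omega$. It is the unique section with residue $1$ at each finite marking and residue $-r$ at $\infty$. At a node of a fibre its residue is, up to sign, the number of markings which the node separates from $\infty$. This is not zero. So the divisor of zeros $Z$ of this section is contained in $\cP^*$, and it is proper over $Y$.

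Over $\cP^*$, the bundle $\cV$ descends to a $G$-equivariant bundle $\cV_W$. Multiplying by $dg/g$ and taking $H$-invariants, we obtain
\begin{equation}\label{local}
\ov{q_!W}=-q_*\big([\cV_W]\cdot[\omega|_Z]\big)\qquad\mbox{in }K([Y/G]).
\end{equation}

\smallskip
\emph{Step 3: conclusion.}
Let $\wt C\to C$ be an equivariant logarithmic resolution which is an isomorphism over $\cP^*$. Then $[\wt C/(G\times H)]$ is a model of $\C(X)$, and it contains $[\cP^*/G]$ as an open substack. The class $\ov V$ lives on this model and restricts to $[\cV_{V_1}]-[\cV_{V_2}]$. So this difference is negligible. The operation on the right of \eqref{local} is a $K(BG)$-linear map $K([\cP^*/G])\to K([Y/G])$, and Lemma \ref{adams}(b) applies.
\end{proof}

\subsection{Proof of Theorem \ref{general}}

First let $f=q$ be a punctured line. By Brauer's induction theorem, $\beta V=\sum m_i\,g_{i*}L_i$. Here $m_i\in\Z$, the $g_i$ are finite \'etale maps to $X$, and the $L_i$ have rank one and finite order. Put
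$$
\rho=\sum m_i\,g_{i*}\beta L_i .
$$
The $\beta L_i$ have rank one and order prime to $\ell$, so $q_!\rho$ is good by Corollary \ref{rankone}. By \eqref{red} we have $\beta\rho=\beta V$. Hence $\ov V-\ov\rho=\delta(V)-\delta(\rho)$ is negligible. Using \eqref{red} again,
$$
\delta(q_!V)-\delta(q_!\rho)=\ov{q_!(V-\rho)}.
$$
This is negligible by Proposition \ref{line}. So $q_!V$ is good.

In general we may assume that $f$ is dominant, and we use induction on $d=\dim X-\dim U$. We may shrink $U$. We may also replace $X$ by a dense open subset. Indeed, the complement is a union of smooth strata of smaller dimension, on which $V$ is good by Lemma \ref{formal}(a).

If $d=0$, we may then assume that $f$ is finite \'etale, and Lemma \ref{formal}(c) applies. If $d>0$, choose a function on $X$ which is transcendental over $\C(U)$. After shrinking, we obtain a factorization $f=q\circ f'$, where $q$ is a punctured line and the direct images under $f'$ of the constituents of $V$ are local systems. The class $f'_!V$ is good by induction. So $f_!V=q_!f'_!V$ is good by the first case. \qed

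\subsection{Proofs of the statements of the introduction}

\begin{proof}[Proof of Theorem \ref{main}]
Stratify $X$ by smooth connected quasi-projective varieties. By Lemma \ref{formal}(b) and Theorem \ref{general}, the class $V=\sum(-1)^i[V^i]$ is good. By Lemma \ref{inj}, $\chi-\ov{\beta V}$ is killed by a power of $\Psi$ in $\Kpar(S,D)[1/\ell]$. This is the assertion for $\ell\mid n$.

The roots of unity which occur in the definition of $\beta V$ have bounded order prime to $\ell$. So there is $a>0$ with $\Psi^a\beta V=\beta V$. Replacing $a$ by a multiple, we get
$$
\Psi^a\chi=\ov{\beta V}=\Psi^{2a}\chi .
$$
If $\ell\nmid n$, then $\Psi$ is injective on $K(S_n)$ by Lemma \ref{adams}(a). Hence $\chi=\Psi^a\chi=\ov{\beta V}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{level}]
A root of unity congruent to $1$ modulo $N$ equals $1$. So the local monodromy is unipotent and we can take $n=1$. For a prime $\ell\mid N$, the class $\beta_\ell V^i$ is trivial of rank $\operatorname{rk}V^i$. By Theorem \ref{main} and Lemma \ref{inj}, the difference of the two sides is killed in $K_0(S)$ by a power of $\ell$. This holds for two different primes, so the difference is zero.
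\end{proof}

\begin{proof}[Proof of Corollary \ref{torsion}]
A multiple of $L$ is defined over $\Q$. So the characteristic polynomials of the monodromy on $V^i$ have rational coefficients, and Frobenius permutes the residues of their roots. Hence $\psi^\ell\beta_\ell V^i=\beta_\ell V^i$. The first assertion follows from Theorem \ref{main}.

We now argue as in \cite{MR}. Since $c_j(\psi^\ell\chi)=\ell^jc_j(\chi)$, we get $(\ell^j-1)c_j(\chi)=0$ in $CH^j(S_n)[1/\ell]$. So $c_j(\chi)$ has finite order $o$, and $o$ divides $\ell^j-1$ for every prime $\ell\nmid no$. By Dirichlet's theorem, the exponent of $(\Z/o)^\times$ divides $j$. This means that $o$ divides $N_j$.

For optimality we use the classical free actions on spheres; compare \cite{EM}. Let $p^a>1$ be the exact power of a prime $p$ in $N_j$. If $p=2$ and $j$ is even, let $G$ be the generalized quaternion group of order $2^a$. Otherwise let $G$ be cyclic of order $p^a$. The sum of the faithful irreducible representations of $G$ has rational character. Its dimension is $2^{a-2}$ in the first case and $p^{a-1}(p-1)$ in the second, and so it divides $j$. A multiple $\rho$ of dimension $j$ acts freely on the unit sphere. Therefore $c_j(\rho)$ has order $|G|$ in $H^{2j}(G,\Z)$.

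The Godeaux--Serre construction gives a smooth projective variety $S$ with a $G$-torsor such that $H^{2j}(G,\Z)\to H^{2j}(S,\Z)$ is injective. Take $X=U=S$, and let $L$ be defined by $\rho$. The order of $c_j(\chi)$ is then divisible by $p^a$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{single}]
The alternating sum is good, and so are all its terms but one. Hence every $V^i$ is good, for every $\ell$. The arguments above then apply to $V^i$ in place of $V$. In the three examples, the cohomology outside the middle degree has finite monodromy.
\end{proof}

\section{Appendix: Steenbrink's theorem with a singular total space}

We use the following case of the theorem of Iyer and Simpson \cite[Theorem 6.1]{IS}. Consider a semistable family of pointed curves over a smooth curve, with smooth total space. Take a logarithmic connection on it whose residues are nilpotent along the vertical boundary components and have only the eigenvalue $1$ along the marked sections. Then the relative logarithmic de Rham cohomology sheaves are locally free, and their Gauss--Manin connections are logarithmic with nilpotent residues. In \S 5 we needed a version in which the total space may be singular.

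Let $(Y,J)$ be a pair. Let $q:C\to Y$ be a projective family of nodal curves with smooth components, smooth over $Y-J$. Let $\Sigma$ be a divisor in the smooth locus of $q$ which is finite and \'etale over $Y$. Put $C^\circ=C-\Sigma-q^{-1}(J)$. Let $V$ be a local system on $C^\circ$ with unipotent monodromy along the boundary of a logarithmic resolution of $C$.

\begin{proposition}\label{steenbrink}
The flat bundle of $V$ has a natural extension to a vector bundle $\cV$ on $C$. It pulls back to Deligne's extension on any smooth variety on which the preimage of the boundary is a normal crossing divisor. The cohomology sheaves of
$$
\cF=Rq_*\big(\cV(-\Sigma)\stackrel{\nabla}{\longrightarrow}\cV(-\Sigma)\otimes\omega_{C/Y}(\Sigma)\big)
$$
are the Deligne extensions of the local systems $R^i(q|_{C^\circ})_!V$, and these are unipotent along $J$.
\end{proposition}
\begin{proof}
Locally in the analytic topology, $C$ is a normal toric variety and $C^\circ$ is its torus. Choose monomials $z_i$ forming a basis of the lattice dual to the local fundamental group. Let $A_i$ be the logarithms of the monodromy along the dual loops. They commute and are nilpotent. As $u$ runs through a basis of multivalued flat sections, the sections
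$$
\exp\Big(-\frac1{2\pi\sqrt{-1}}\sum A_i\log z_i\Big)u
$$
are single-valued and generate a free module. On a smooth variety as in the statement, each $z_i$ pulls back to a unit times a Laurent monomial in the boundary coordinates. So these sections pull back to a frame of Deligne's extension.

Define $\cV$ as the direct image of Deligne's extension from a logarithmic resolution. By normality it is locally the free module just described. The relative connection has the stated form, because the $d\log z_i$ are sections of $\omega_{C/Y}(\Sigma)$.

The complex $\cF$ is perfect and commutes with base change. Over $Y-J$ it computes cohomology with compact supports, since for nilpotent $A$ the operator $z\partial_z+A$ is bijective on germs vanishing at $z=0$. The remaining assertions are \'etale local on $Y$, so we may assume that $\Sigma$ is a union of sections.

Let $T\to Y$ be a smooth curve not mapping into $J$. The surface $C_T$ has singularities of the form $w_1w_2=t^a$. Its minimal resolution $\rho$ is crepant, satisfies $R\rho_*\cO=\cO$, and has a source which is semistable over $T$. So the derived restriction of $\cF$ to $T$ is the relative logarithmic de Rham cohomology of $\rho^*\cV(-\Sigma)$. By the theorem quoted above, its cohomology sheaves are locally free and are Deligne extensions with nilpotent residues.

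Every point $y\in Y$ lies on such a curve, so $\dim H^i(\cF\otimes^L\kappa(y))$ is constant. Hence the cohomology sheaves of $\cF$ are locally free and commute with base change. Their Gauss--Manin connections are regular and unipotent along $J$, since this is so on curves. Finally, consider their identification with the Deligne extensions over $Y-J$. Neither it nor its inverse has a pole on a general curve transverse to a component of $J$. So it extends to an isomorphism over $Y$.
\end{proof}

\end{document}
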